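\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{times}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\pp{\mathfrak{p}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Multiplicative Convolutions with Slow Fourier Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Bourgain, the $n$-fold multiplicative convolution of an $s$-dimensional measure on the line has power Fourier decay once $n$ is large. The known decay exponents are exponentially small in $1/s$. We show that this loss is necessary when $n$ is of order $1/s$: for $1/s \leq n \leq c/s^2$ the exponent can be as small as $\exp(-c/(ns^2))$. We prove the same for multilinear exponential sums modulo every large prime, where it matches a bound of Garaev up to the constant in the exponential.
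\end{abstract}

\section{Introduction}\label{intro}

\subsection{Basic Notation}

We write $|x|$ for the Euclidean norm of $x \in \RR^d$ and $|A|$ for the number of elements of a finite set $A$. Throughout, $0<s<1$ and $n$ is a positive integer. The notation $a \lesssim b$ means $a \leq Cb$ with $C$ depending only on $n$ and $s$.

The Fourier transform of a finite measure $\mu$ on $\RR$ is $\widehat{\mu}(\xi) = \int e^{-2\pi i \xi x} d\mu(x)$. We call $\mu$ \emph{$s$-Frostman} if there is a constant $C$ such that every interval of length $r$ has measure at most $Cr^s$. The multiplicative convolution $\mu_1 \odot \cdots \odot \mu_n$ is the image of the product measure under $(x_1,\ldots,x_n) \mapsto x_1 \cdots x_n$. It is abbreviated to $\mu^{\odot n}$ when all the factors equal $\mu$.

For a prime $p$ and a non-empty set $X \subseteq \FF_p^{\times}$, put
$$
S_X(\xi) = \frac{1}{|X|^n} \sum_{x_1,\ldots,x_n \in X} e^{2\pi i \xi x_1 \cdots x_n/p} \quad \forall \xi \in \FF_p.
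$$

\subsection{Background}

One of the main consequences of the sum-product phenomenon is that repeated multiplication produces Fourier decay. Two exponents measure how much.

Let $\tau(n,s)$ be the supremum of the numbers $\tau \geq 0$ such that $|\xi|^{\tau}|\widehat{\mu^{\odot n}}(\xi)|$ is bounded for every $s$-Frostman probability measure $\mu$ on $[1,2]$.

Let $\kappa(n,s)$ be the supremum of the numbers $\kappa \geq 0$ such that, for all large primes $p$ and all $X \subseteq \FF_p^{\times}$ with $|X| \geq p^s$,
$$
\max_{\xi \neq 0} |S_X(\xi)| \leq p^{-\kappa}.
$$

Examples built from arithmetic progressions show that both exponents vanish when $ns<1$.

Bourgain, Glibichuk, and Konyagin \cite{BGK} proved that $\kappa(n,s)>0$ when $n$ is large in terms of $s$. Bourgain \cite{Bourgain-2009} then showed that $ns>1$ is enough. On the line, Bourgain \cite{Bourgain-2010} deduced from his discretized sum-product theorem that $\tau(n,s)>0$ for large $n$, and Orponen, de Saxc\'e, and Shmerkin \cite{OSS} showed that here too $ns>1$ is enough. Bourgain's estimate and its complex analogue are the main inputs in the proofs by Bourgain and Dyatlov \cite{BD} and by Li, Naud, and Pan \cite{LNP} that Patterson--Sullivan measures have power Fourier decay. For recent work on explicit exponents in that setting, see Lequen and Sahlsten \cite{LS}.

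So it is understood when the exponents are positive. Their size is much less clear. When $n$ is a large constant multiple of $1/s$, the lower bound for $\tau(n,s)$ in \cite{OSS} has the shape $2^{-C/s}$. In prime fields, Garaev \cite{Garaev} proved the following. Fix $n \geq 3$ and $\epsilon>0$. If $p$ is large and $X_1,\ldots,X_n \subseteq \FF_p^{\times}$ satisfy $|X_1||X_2|(|X_3|\cdots|X_n|)^{1/81} > p^{1+\epsilon}$, then
\begin{align}\label{garaev}
\Big| \sum_{x_1 \in X_1} \cdots \sum_{x_n \in X_n} e^{2\pi i x_1 \cdots x_n/p} \Big| \lesssim |X_1| \cdots |X_n| \, p^{-0.45 \epsilon/2^n}.
\end{align}
Again the saving is exponentially small in $1/s$ for sets of size $p^s$.

The standard examples are far from these bounds. For instance, a geometric progression and Parseval's identity give $\kappa(n,s) \leq s/2$. We know of no earlier example with $ns \geq 2$ that forces either exponent below a power of $s$. Since the proofs lose a constant factor in the exponent at each application of the Cauchy--Schwarz inequality, one may ask whether the exponential loss belongs to the problem or only to the method.

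\subsection{Statement of Results}

We show that it belongs to the problem.

\begin{thm}\label{main-thm}
There is an absolute constant $c>0$ with the following property. Suppose
\begin{align}\label{range}
\frac{1}{s} \leq n \leq \frac{c}{s^2}, \qquad \tau = \exp\Big(-\frac{c}{ns^2}\Big).
\end{align}
Then there is an $s$-Frostman probability measure $\mu$ on $[1,2]$ such that
$$
\limsup_{|\xi| \rightarrow \infty} |\xi|^{\tau} |\widehat{\mu^{\odot n}}(\xi)| = \infty.
$$
In particular, $\tau(n,s) \leq \exp(-c/(ns^2))$.
\end{thm}

Thus $\tau(n,s)$ is exponentially small in $1/s$ when $ns$ is any fixed constant greater than $1$, however large. It remains smaller than every power of $s$ as long as $n \leq s^{-2+\epsilon}$.

We work with rings of integers, as in Hambrook's construction of explicit Salem sets in the plane \cite{Hambrook}. To extend Kaufman's method \cite{Kaufman}, he turned $\ZZ^2$ into the ring of Gaussian integers, so that multiplication by a lattice point becomes compatible with Fourier series. Fraser and Hambrook \cite{FH} did the same in $\RR^d$ with the integers of a number field of degree $d$. In those papers the ring structure is used to produce Fourier decay. We use it to prevent decay. Products of algebraic integers stay in one lattice in $\RR^d$. If their conjugates are not too large, they correlate with a periodized bump function whose Fourier series is known, and this correlation can be seen in a single coordinate.

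Our factors will be random units in a field of large degree. The logarithms of the conjugates of a product of $n$ such units perform a random walk, so they typically have size $\sqrt{n}$ rather than $n$. This is what takes us past the threshold $n = 1/s$ and up to $n \approx 1/s^2$. The number $\tau$ in \eqref{range} is essentially the Gaussian tail probability for one conjugate.

The fields come from a class field tower. Such towers were used by OpenAI \cite{OpenAI} to disprove the unit distance conjecture. The idea of taking the units in a box, counting them with a regulator bound, and reducing them modulo a split prime is from the disproof of the real sum-product conjecture by Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ}. What we add is the random walk estimate (Lemma \ref{sets}), a way to obtain the Frostman condition at all scales by choosing the real embedding (Lemma \ref{embedding}), and the passage to Fourier coefficients.

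The construction also works modulo every large prime.

\begin{thm}\label{prime-thm}
Assume \eqref{range}. For every sufficiently large prime $p$ there is a set $X \subseteq \FF_p^{\times}$ with $|X| \geq p^s$ and
$$
\max_{\xi \neq 0} |S_X(\xi)| \geq p^{-\tau}.
$$
\end{thm}

Take $n_0 = \lceil 162/s \rceil + 2$ and $\epsilon = 1$ in \eqref{garaev}. Freezing any remaining variables, we get $\kappa(n,s) \geq 0.45 \cdot 2^{-n_0}$ for all $n \geq n_0$. Together with Theorem \ref{prime-thm}, this determines the order of $\ln \kappa(n,s)$ when $n$ is a large multiple of $1/s$.

\begin{thm}\label{sharp-thm}
For every $A \geq 200$ there are $c_1,c_2>0$ such that, for all sufficiently small $s$,
$$
e^{-c_1/s} \leq \kappa(\lceil A/s \rceil,s) \leq e^{-c_2/s}.
$$
\end{thm}

The large coefficients in Theorem \ref{prime-thm} are not isolated. Even a sum of exponentially many products is far from uniformly distributed in the mean square sense.

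\begin{thm}\label{energy-thm}
The set $X$ in Theorem \ref{prime-thm} can be chosen so that, for every positive integer $N \leq 1/\tau$, the equation
$$
\sum_{l=1}^{N} x_{l,1} \cdots x_{l,n} = \sum_{l=1}^{N} y_{l,1} \cdots y_{l,n}
$$
has at least $p^{1/10} \cdot |X|^{2Nn}/p$ solutions with all variables in $X$.
\end{thm}

Our results give no information when $n$ is much larger than $s^{-2}$, and they do not apply to multiplicative subgroups of $\FF_p^{\times}$. We do not know whether $\tau(n,s)$ and $\kappa(n,s)$ are bounded below by a power of $s$ for such $n$.

Sections \ref{part 1} to \ref{part 5} contain the proof of Theorem \ref{main-thm}. Theorems \ref{prime-thm} and \ref{energy-thm} are proved in section \ref{part 6}.

\section{Proof of Theorem \ref{main-thm}: The Field $K$}\label{part 1}

We need the Golod--Shafarevich theorem \cite{GS} in the following form (see \cite{Schoof} or \cite[Ch.~X]{NSW}). Let $F$ be a number field, and let $S$ be a finite set of places containing the infinite ones. Write $\mathrm{Cl}_S$ for the $S$-class group, $\OO_S^{\times}$ for the group of $S$-units, and $\rk_2 G$ for the dimension of $G/G^2$ over $\FF_2$. If
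\begin{align}\label{GS}
\rk_2 \mathrm{Cl}_S > 2 + 2\sqrt{\rk_2 \OO_S^{\times} + 1},
\end{align}
then the maximal unramified pro-$2$ extension of $F$ in which every place of $S$ splits completely is infinite.

\begin{lemma}\label{field}
There are absolute constants $\rho \geq 1$ and $p_0$ with the following property. For every prime $p > p_0$ and every power of two $d \geq 2$, there is a totally real field $K$ of degree $d$ which has a prime ideal $\pp$ of norm $p$ and regulator $R_K \leq \rho^d$.
\end{lemma}
\begin{proof}
Let $a$ be the product of the first ten odd primes, let $b$ be the product of the next ten, and put $p_0 = ab$. One of $a$, $b$, $ab$ is a square modulo $p$. So $p$ splits in a real quadratic field $F$ which has discriminant at most $4ab$ and at least ten ramified primes. By genus theory, the class group of $F$ has $2$-rank at least $8$.

Let $S$ consist of the two infinite places and one prime above $p$. Then $\rk_2 \mathrm{Cl}_S \geq 7$ and $\rk_2 \OO_S^{\times} = 3$, so \eqref{GS} holds. An infinite pro-$2$ group has open subgroups of every $2$-power index. Hence $F$ has an unramified extension $K$, of degree $d$ over $\QQ$, in which the places of $S$ split completely. This field is totally real and has a prime ideal of norm $p$. Its discriminant satisfies $D_K \leq \rho^d$ with $\rho = 2\sqrt{ab}$.

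It remains to recall why $R_K \leq D_K$. Let $h_K$ be the class number. Hecke's integral formula \cite[Ch.~XIII and XVI]{Lang} gives, for real $z>1$,
$$
\frac{2^{d-1} h_K R_K}{z(z-1)} \leq D_K^{z/2} \pi^{-dz/2} \Gamma(z/2)^d \zeta_K(z).
$$
Take $z=2$ and use $\zeta_K(2) \leq (\pi^2/6)^d$.
\end{proof}

We now fix the parameters. The absolute constants are
$$
Y = e^{10}\rho, \qquad c = \frac{1}{1000Y^2}.
$$
Given $n$ and $s$ as in \eqref{range}, define
$$
B = \frac{1}{10s}, \qquad \gamma = \exp\Big(-\frac{B^2}{2nY^2}\Big) = \exp\Big(-\frac{5c}{ns^2}\Big).
$$
Since $s \leq ns^2 \leq c$ and $B \leq n$, we have
\begin{align}\label{params}
s \leq \frac{1}{4Y}, \qquad B \geq 100Y^2, \qquad e^{-2B} \leq \gamma \leq \min\{\tau, 1/100\}.
\end{align}
From now on $d$ is a power of two which is sufficiently large in terms of $n$ and $s$, and $K$ is a field of degree $d$ given by Lemma \ref{field}. The choice of $p$ plays no role until section \ref{part 6}. Put
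$$
m = \lceil e^{4d} \rceil, \qquad R = e^{3B}, \qquad \delta = e^{-5Bd}.
$$

Let $\OO_K$ be the ring of integers of $K$, and let $\sigma_1,\ldots,\sigma_d$ be the real embeddings. Let $H$ be the hyperplane $\{w \in \RR^d : w_1 + \cdots + w_d = 0\}$. For $a \in H$, define the lattice
$$
L_a = \{ (e^{a_1}\sigma_1(\alpha),\ldots,e^{a_d}\sigma_d(\alpha)) : \alpha \in \OO_K \} \subseteq \RR^d.
$$
The norm of a non-zero algebraic integer is a non-zero integer. Therefore
\begin{align}\label{norm}
|y_1 \cdots y_d| \geq 1 \quad \forall y \in L_a, \ y \neq 0.
\end{align}
Define
$$
\Lambda = \{ (\ln \sigma_1(u),\ldots,\ln \sigma_d(u)) : u \text{ is the square of a unit of } \OO_K \}.
$$
By Dirichlet's unit theorem, $\Lambda$ is a lattice in $H$ with
\begin{align}\label{covol}
\covol(\Lambda) = 2^{d-1}\sqrt{d}\, R_K \leq 2^{d-1}\sqrt{d}\,\rho^d.
\end{align}
Writing $\exp(w) = (e^{w_1},\ldots,e^{w_d})$, we have
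\begin{align}\label{exp}
\exp(w) \in L_a \quad \forall a \in H, \ w \in a + \Lambda.
\end{align}

\section{Proof of Theorem \ref{main-thm}: The Sets $A_1,\ldots,A_n$}\label{part 2}

Call a tuple $(w^{(1)},\ldots,w^{(n)}) \in H^n$ \emph{good} if
$$
w^{(1)} + \cdots + w^{(n)} \in [-2B,2B]^d.
$$
We have no control over the shape of $\Lambda$, so we cannot analyze a random walk on $\Lambda$ directly. We pass to random cosets, which makes the walk exactly a continuous one.

\begin{lemma}\label{sets}
There are points $a^{(1)},\ldots,a^{(n)} \in H$ and sets
$$
A_k \subseteq (a^{(k)} + \Lambda) \cap [-2Y,2Y]^d, \qquad |A_k| = m \qquad (1 \leq k \leq n)
$$
such that $A_1 \times \cdots \times A_n$ contains at least $\frac{1}{2} e^{-3\gamma d} m^n$ good tuples.
\end{lemma}
\begin{proof}
Let $V$ be uniformly distributed on $[-Y,Y]^d$, and let $W$ be its orthogonal projection onto $H$. This projection subtracts the mean of the coordinates from each coordinate, so $W \in [-2Y,2Y]^d$. A line meets the cube in a segment of length at most $2Y\sqrt{d}$. Hence $W$ has a density $f$ on $H$ with $f \leq \sqrt{d}\,(2Y)^{1-d}$. By \eqref{covol},
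\begin{align}\label{density}
\|f\|_{\infty} \covol(\Lambda) \leq dY e^{-10d}.
\end{align}

Let $V^{(1)},\ldots,V^{(n)}$ be independent copies of $V$, with projections $W^{(1)},\ldots,W^{(n)}$. The $d$ coordinates of $V^{(1)} + \cdots + V^{(n)}$ are independent. By Hoeffding's inequality, each one exceeds $B$ in absolute value with probability at most $2\gamma$. If none of them does, then $(W^{(1)},\ldots,W^{(n)})$ is good. So
\begin{align}\label{walk}
\mathbb{P}\big( (W^{(1)},\ldots,W^{(n)}) \text{ is good} \big) \geq (1-2\gamma)^d \geq e^{-3\gamma d}.
\end{align}

Let $P$ be a fundamental domain for $\Lambda$ in $H$. The function $F(a) = \sum_{w \in a + \Lambda} f(w)$ is a probability density on $P$. Independently for each $k$, do the following. First choose $a^{(k)} \in P$ with density $F$. Then, given $a^{(k)}$, choose $m$ independent samples from $a^{(k)} + \Lambda$, taking $w$ with probability $f(w)/F(a^{(k)})$.

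Each individual sample has density $f$. So a tuple consisting of one sample for each $k$ has the same law as $(W^{(1)},\ldots,W^{(n)})$. Let $Z \in [0,1]$ be the proportion of these $m^n$ tuples that are good. By \eqref{walk}, $\mathbb{E} Z \geq e^{-3\gamma d}$.

Two given samples with the same $k$ coincide with probability
$$
\int_{P} \sum_{w \in a + \Lambda} \frac{f(w)^2}{F(a)} \, da \leq \|f\|_{\infty} \covol(\Lambda),
$$
where the integrand is taken to be $0$ if $F(a)=0$. By \eqref{density}, the probability of any such coincidence is at most $nm^2 dY e^{-10d} \leq e^{-d}$. Hence there is an outcome with no coincidence and with
$$
Z \geq e^{-3\gamma d} - e^{-d} \geq \tfrac{1}{2} e^{-3\gamma d}.
$$
Let $A_k$ be the $k$-th set of samples in this outcome.
\end{proof}

Put $a = a^{(1)} + \cdots + a^{(n)}$. By \eqref{exp}, every good tuple in $A_1 \times \cdots \times A_n$ satisfies
\begin{align}\label{product}
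\exp(w^{(1)} + \cdots + w^{(n)}) \in L_a \cap [0,e^{2B}]^d.
\end{align}

\section{Proof of Theorem \ref{main-thm}: A Lemma For Choosing the Embedding}\label{part 3}

To obtain measures on the line we will keep just one coordinate. The points of $A_k$ might cluster in any particular coordinate, but \eqref{norm} prevents them from clustering in many coordinates at once.

\begin{lemma}\label{embedding}
There are an index $j \in \{1,\ldots,d\}$, numbers $b_k \in [-2Y,2Y]$, and sets $A_k' \subseteq A_k$ $(1 \leq k \leq n)$ with the following properties.
\begin{itemize}
\item[(a)] The number of good tuples in $A_1' \times \cdots \times A_n'$ is $\gtrsim e^{-3\gamma d} m^n$.
\item[(b)] $b_k \leq w_j \leq b_k + 1/2$ for all $w \in A_k'$.
\item[(c)] $|\{ w \in A_k' : w_j \in I \}| \lesssim r^s m$ for every interval $I$ of length $r \geq \delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $w,w'$ be distinct points of $A_k$. By \eqref{norm} and \eqref{exp}, $\prod_l |e^{w_l} - e^{w_l'}| \geq 1$. Each factor is at most $e^{2Y}\min\{1,|w_l - w_l'|\}$. Therefore
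\begin{align}\label{separation}
\prod_{l=1}^{d} \min\{1,|w_l - w_l'|\} \geq e^{-2Yd}.
\end{align}

Put $q_0 = 8Yn$, and let $\mathcal{Q}$ be the set of numbers $q_0, 2q_0, 4q_0, \ldots$ that do not exceed $5Bd$. Note $|\mathcal{Q}| \lesssim \ln d$. For $q \in \mathcal{Q}$, a \emph{$q$-cell} is an interval $[ve^{-q},(v+1)e^{-q})$ with $v \in \ZZ$.

Fix $k$. Say that $w \in A_k$ is \emph{$q$-heavy at $l$} if the $q$-cell containing $w_l$ contains the $l$-th coordinates of more than $e^{-2sq}m$ points of $A_k$. For given $q$ and $l$, there are fewer than $e^{2sq}$ cells of this kind.

Put $J(q) = \lfloor 2Yd/q \rfloor + 1$. Since $qJ(q) > 2Yd$, it follows from \eqref{separation} that a point of $A_k$ is determined by the $q$-cells of any $J(q)$ of its coordinates. So the number of points of $A_k$ that are $q$-heavy at $J(q)$ or more indices is at most
$$
2^d e^{2sqJ(q)} \leq 2^d e^{4sYd + 2sq} \leq 2^d e^{2d}.
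$$
Here we used $s \leq 1/(4Y)$ and $q \leq 5Bd = d/(2s)$. Call a point \emph{exceptional} if this happens for some $q \in \mathcal{Q}$. The proportion of tuples in $A_1 \times \cdots \times A_n$ with an exceptional entry is at most
$$
n |\mathcal{Q}| 2^d e^{2d}/m \leq e^{-d}.
$$
By Lemma \ref{sets}, at least $\frac{1}{4} e^{-3\gamma d} m^n$ good tuples have no exceptional entry.

Say that $w$ is \emph{light at $l$} if it is not $q$-heavy at $l$ for any $q \in \mathcal{Q}$. If $w$ is not exceptional, then the number of indices at which it is not light is at most
$$
\sum_{q \in \mathcal{Q}} \frac{2Yd}{q} \leq \frac{4Yd}{q_0} = \frac{d}{2n}.
$$
So, for a tuple with no exceptional entry, there are at least $d/2$ indices at which all $n$ entries are light. Averaging over the indices, we find $j$ such that at least $\frac{1}{8} e^{-3\gamma d} m^n$ good tuples have all their entries light at $j$.

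Cover $[-2Y,2Y]$ by at most $8Y+1$ intervals of length $1/2$ with left endpoints in $[-2Y,2Y]$. For some choice $[b_k,b_k+1/2]$ $(1 \leq k \leq n)$ of these intervals, a proportion at least $(8Y+1)^{-n}$ of the tuples just found have $w^{(k)}_j \in [b_k,b_k+1/2]$ for all $k$. Define
$$
A_k' = \{ w \in A_k : w \text{ is light at } j \text{ and } w_j \in [b_k,b_k+1/2] \}.
$$
Then (a) and (b) hold.

Property (c) is trivial if $r > e^{-q_0}$. If $\delta \leq r \leq e^{-q_0}$, choose $q \in \mathcal{Q}$ with $q \leq \ln(1/r) < 2q$. Then $I$ meets at most two $q$-cells. The points of $A_k'$ are light at $j$, so each cell contains $w_j$ for at most $e^{-2sq}m \leq r^s m$ points $w \in A_k'$.
\end{proof}

\section{Proof of Theorem \ref{main-thm}: The Function $h$}\label{part 4}

We begin with a packing estimate.

\begin{lemma}\label{gaussian}
If $L \subseteq \RR^d$ is a lattice and $|y_1 \cdots y_d| \geq 2^d$ for all non-zero $y \in L$, then
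$$
\sum_{y \in L} e^{-\pi |y|^2} \leq 2.
$$
\end{lemma}
\begin{proof}
By the inequality of arithmetic and geometric means, distinct points of $L$ are at least $2\sqrt{d}$ apart. Comparing volumes, at most $(2v+3)^d$ points of $L$ satisfy $|y| < 2(v+1)\sqrt{d}$. So the sum is at most
$$
1 + \sum_{v=1}^{\infty} \big( (2v+3) e^{-4\pi v^2} \big)^d \leq 2. \qedhere
$$
\end{proof}

Let $j$ be the index from Lemma \ref{embedding}, and let $\mathbf{e}_j$ be the $j$-th standard basis vector. For $U>0$, define
$$
G_U(y) = \exp\Big( -\pi U^2 y_j^2 - \pi R^{-2} \sum_{l \neq j} y_l^2 \Big) \quad \forall y \in \RR^d.
$$
Put $T_0 = 2^d R^{d-1}$ and $T = e^d T_0$. Note
\begin{align}\label{T}
e^{2Bd + 2Yn} \leq T_0 \leq T \leq e^{4Bd}.
\end{align}
We periodize $G_T$ over $L_a$ and restrict the result to the $j$-th axis:
$$
h(t) = \sum_{y \in L_a} G_T(y - t\mathbf{e}_j) \quad \forall t \in \RR.
$$
Then $h$ is positive. Suppose $y \in L_a \cap [0,e^{2B}]^d$. Keeping only the term indexed by $y$, and using $e^{4B}/R^2 = e^{-2B} \leq \gamma$, we get
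\begin{align}\label{h lower}
h(t) \geq e^{-\pi} e^{-\pi \gamma d} \quad \text{whenever } |t - y_j| \leq 1/T.
\end{align}

\begin{lemma}\label{test}
For every Borel probability measure $\nu$ on $\RR$,
$$
\int h \, d\nu \leq 2e^{\pi - d} + 2 \sup_{|\eta| \geq T_0} |\widehat{\nu}(\eta)|.
$$
\end{lemma}
\begin{proof}
Multiply the $j$-th coordinate of $L_a$ by $T_0$ and the other coordinates by $1/R$. By \eqref{norm}, the resulting lattice satisfies the hypothesis of Lemma \ref{gaussian}. Hence
\begin{align}\label{mass}
h(0) \leq \sum_{y \in L_a} G_{T_0}(y) \leq 2.
\end{align}

The Fourier transform of $G_U$ on $\RR^d$ is
$$
\widehat{G_U}(\xi) = \frac{R^{d-1}}{U} \exp\Big( -\pi U^{-2} \xi_j^2 - \pi R^{2} \sum_{l \neq j} \xi_l^2 \Big).
$$
Let $L_a^{\ast}$ be the dual lattice. By Poisson summation,
$$
h(t) = \sum_{\xi \in L_a^{\ast}} c_{\xi} e^{-2\pi i \xi_j t}, \qquad c_{\xi} = \frac{\widehat{G_T}(\xi)}{\covol(L_a)} > 0.
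$$
In particular, $\sum_{\xi} c_{\xi} = h(0) \leq 2$.

If $|\xi_j| < T_0$, then $\widehat{G_T}(\xi) \leq e^{\pi} (T_0/T) \widehat{G_{T_0}}(\xi)$. So Poisson summation and \eqref{mass} give
$$
\sum_{|\xi_j| < T_0} c_{\xi} \leq e^{\pi - d} \sum_{y \in L_a} G_{T_0}(y) \leq 2e^{\pi - d}.
$$
Now split the sum $\int h \, d\nu = \sum_{\xi} c_{\xi} \widehat{\nu}(\xi_j)$ according to whether $|\xi_j| < T_0$.
\end{proof}

\section{Proof of Theorem \ref{main-thm}: The Measure $\mu$}\label{part 5}

For $w \in A_k'$, place mass $1/m$ uniformly on the interval $[w_j, w_j + \delta]$. Let $\lambda_k$ be the sum of these measures over $w \in A_k'$. Its total mass is at most $1$.

Let $I$ be an interval of length $r$. If $[w_j,w_j+\delta]$ meets $I$, then $w_j$ lies in a fixed interval of length $r + \delta$. By Lemma \ref{embedding}(c),
$$
\lambda_k(I) \lesssim (r+\delta)^s \min\{1, r/\delta\} \lesssim r^s.
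$$
Let $\mu_{k,d}$ be the image of $\lambda_k$ under $t \mapsto e^{t - b_k}$. By Lemma \ref{embedding}(b), it is supported in $[1,2]$. The logarithm is $1$-Lipschitz on $[1,2]$, so
\begin{align}\label{frostman}
\mu_{k,d}(I) \lesssim r^s \quad \text{for every interval } I \text{ of length } r.
\end{align}

We carry out this construction for every sufficiently large power of two $d$, and define
$$
\mu = \frac{1}{M} \sum_{d} \frac{1}{d} \sum_{k=1}^{n} \mu_{k,d},
$$
where $M$ is chosen to make $\mu$ a probability measure. The series $\sum_d 1/d$ over powers of two converges. So $0 < M \lesssim 1$, and $\mu$ is $s$-Frostman by \eqref{frostman}.

Fix one value of $d$ again. As measures,
\begin{align}\label{domination}
\mu^{\odot n} \geq (Md)^{-n} \, \mu_{1,d} \odot \cdots \odot \mu_{n,d}.
\end{align}
Put $b = b_1 + \cdots + b_n$, so that $|b| \leq 2Yn$. Let $\nu$ be the image of $\mu^{\odot n}$ under $t \mapsto e^b t$.

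Consider a good tuple in $A_1' \times \cdots \times A_n'$, and let $y = \exp(w^{(1)} + \cdots + w^{(n)})$. This tuple contributes mass $m^{-n}$ to $\mu_{1,d} \odot \cdots \odot \mu_{n,d}$. The mass lies on points $t$ with $y_j \leq e^b t \leq e^{n\delta} y_j$. By \eqref{product} and \eqref{T}, these points satisfy
$$
|e^b t - y_j| \leq 2n\delta e^{2B} \leq 1/T,
$$
so \eqref{h lower} applies at $e^b t$. Since $h$ is positive everywhere, we may discard all the other mass. Lemma \ref{embedding}(a) and \eqref{domination} give
$$
\int h \, d\nu \gtrsim d^{-n} e^{-(3+\pi)\gamma d}.
$$

We have $3 + \pi < 7$ and $7\gamma < 1$. So, for large $d$, Lemma \ref{test} provides $\eta$ with $|\eta| \geq T_0$ and $|\widehat{\nu}(\eta)| \geq e^{-7\gamma d}$. Put $\xi = e^b \eta$. Then $|\xi| \geq e^{2Bd}$ by \eqref{T}. Using \eqref{params},
$$
|\widehat{\mu^{\odot n}}(\xi)| = |\widehat{\nu}(\eta)| \geq e^{-7\gamma d} \geq |\xi|^{-7\gamma/(2B)} \geq |\xi|^{-\tau/2}.
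$$
Letting $d \rightarrow \infty$, we obtain such frequencies $\xi$ of arbitrarily large size. Theorem \ref{main-thm} follows.

\section{Proof of Theorems \ref{prime-thm} and \ref{energy-thm}}\label{part 6}

Here reduction modulo a prime ideal takes the place of the real embedding, and Lemma \ref{embedding} is not needed.

Given a large prime $p$, let $d$ be the power of two with
\begin{align}\label{p size}
e^{5Bd} \leq p < e^{10Bd}.
\end{align}
Take $K$ and $\pp$ from Lemma \ref{field}, and let $\phi : \OO_K \rightarrow \OO_K/\pp = \FF_p$ be the reduction map. Take $A_1,\ldots,A_n$ and $a$ from section \ref{part 2}.

For each $w \in A_k$ there is a unique square of a unit, $u(w)$, with $e^{w_l} = e^{a^{(k)}_l} \sigma_l(u(w))$ for all $l$. If $w,w' \in A_k$ are distinct, then the norm of $u(w) - u(w')$ has absolute value
$$
\prod_{l=1}^{d} |e^{w_l} - e^{w_l'}| \leq e^{2Yd} < p.
$$
This norm is not zero, so $u(w) - u(w') \notin \pp$. Thus $w \mapsto \phi(u(w))$ is injective on each $A_k$. Let $X \subseteq \FF_p^{\times}$ be the union of the $n$ images. Since $10Bs = 1$, \eqref{p size} gives
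$$
p^s < e^d \leq m \leq |X| \leq nm.
$$

For $\alpha \in \OO_K$, let $y(\alpha)$ be the corresponding point of $L_a$. The function $h$ is now
$$
h(t) = \sum_{\substack{\alpha \in \OO_K \\ \phi(\alpha) = t}} e^{-\pi |y(\alpha)|^2/R^2} \quad \forall t \in \FF_p.
$$
Its Fourier expansion is
$$
h(t) = \sum_{\xi \in \FF_p} c_{\xi} e^{2\pi i \xi t/p}, \qquad c_{\xi} = \frac{1}{p} \sum_{\alpha \in \OO_K} e^{-\pi |y(\alpha)|^2/R^2} e^{-2\pi i \xi \phi(\alpha)/p}.
$$
The last exponential is a character of the lattice $L_a$. By Poisson summation, $c_{\xi}$ is therefore a positive multiple of the sum of a Gaussian over a translate of $L_a^{\ast}$. Hence $0 < c_{\xi} \leq c_0$.

A non-zero element of $\pp$ has norm at least $p \geq (2R)^d$ in absolute value. Applying Lemma \ref{gaussian} to the lattice $R^{-1}y(\pp)$, we get
\begin{align}\label{c sum}
\sum_{\xi \in \FF_p} c_{\xi} = h(0) \leq 2.
\end{align}
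Poisson summation also shows that $r^{-d} \sum_{y \in L_a} e^{-\pi|y|^2/r^2}$ is a decreasing function of $r>0$. Compare $r=R$ with $r=1/2$, and apply Lemma \ref{gaussian} to $2L_a$. By \eqref{p size},
\begin{align}\label{c zero}
c_0 \leq \frac{2(2R)^d}{p} \leq e^{-3Bd/2}.
\end{align}

Let $(w^{(1)},\ldots,w^{(n)}) \in A_1 \times \cdots \times A_n$ be good, and put $\alpha = u(w^{(1)}) \cdots u(w^{(n)})$. Then $y(\alpha) \in [0,e^{2B}]^d$ by \eqref{product}, so $h(\phi(\alpha)) \geq e^{-\pi\gamma d}$. Distinct good tuples give distinct elements of $X^n$. By Lemma \ref{sets},
$$
\sum_{\xi \in \FF_p} c_{\xi} S_X(\xi) = \frac{1}{|X|^n} \sum_{x_1,\ldots,x_n \in X} h(x_1 \cdots x_n) \geq \frac{1}{2n^n} e^{-(3+\pi)\gamma d}.
$$
Removing the term $\xi = 0$ with \eqref{c zero}, we find that for large $p$
\begin{align}\label{average}
\sum_{\xi \neq 0} c_{\xi} |S_X(\xi)| \geq 2e^{-7\gamma d}.
\end{align}
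By \eqref{c sum} and \eqref{p size}, some $\xi \neq 0$ has
$$
|S_X(\xi)| \geq e^{-7\gamma d} \geq p^{-7\gamma/(5B)} \geq p^{-\tau}.
$$
This proves Theorem \ref{prime-thm}.

Now let $N \leq 1/\tau$, so that $N\gamma \leq 1$. H\"older's inequality, \eqref{c sum}, and \eqref{average} give
$$
\sum_{\xi \neq 0} c_{\xi} |S_X(\xi)|^{2N} \geq 2^{1-2N} \big( 2e^{-7\gamma d} \big)^{2N} \geq e^{-14d}.
$$
Since $c_{\xi} \leq c_0$, it follows from \eqref{c zero}, \eqref{params}, and \eqref{p size} that
$$
\sum_{\xi \in \FF_p} |S_X(\xi)|^{2N} \geq e^{3Bd/2 - 14d} \geq e^{Bd} \geq p^{1/10}.
$$
By orthogonality, the number of solutions in Theorem \ref{energy-thm} equals the left side multiplied by $|X|^{2Nn}/p$. This proves Theorem \ref{energy-thm}.

\end{document}
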